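\documentclass[a4paper,10pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,bm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\renewcommand{\d}{\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dz}{\,\mathrm dz}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\newcommand{\A}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\bG}{\boldsymbol G}
\newcommand{\bE}{\boldsymbol E}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Calder\'on--Zygmund estimates for doubly nonlinear equations]{Calder\'on--Zygmund estimates for\\ doubly nonlinear parabolic equations}
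\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B65, 35K55, 35K65, 35K67, 35K92}

\begin{abstract}
We prove that the spatial gradient of a weak solution to Trudinger's equation with right-hand side $\Div(|F|^{p-2}F)$ is locally as integrable as $F$. This holds for every $p>1$, for every finite integrability exponent above $p$, and for solutions of arbitrary sign. The same is shown for non-negative solutions of the general doubly nonlinear equation in the fast diffusion range below the Sobolev exponent. In that result neither the bound on the exponent nor the sign condition can be dropped.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the transfer of integrability from the datum $F$ to the spatial gradient of a weak solution to Trudinger's equation
\begin{equation}\label{trud}
 \partial_t\big(|u|^{p-2}u\big)-\Div\big(|Du|^{p-2}Du\big)=\Div\big(|F|^{p-2}F\big)
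\end{equation}
in $\Omega_T=\Omega\times(0,T)$. Here $p>1$, and $\Omega$ is an open subset of $\R^n$, $n\ge1$. We view \eqref{trud} as the member $q=p-1$ of the family
\begin{equation}\label{gen}
 \partial_t\big(|u|^{q-1}u\big)-\Div\big(|Du|^{p-2}Du\big)=\Div\big(|F|^{p-2}F\big),\qquad q>0.
\end{equation}
For $q=1$ this is the parabolic $p$-Laplace equation, and for $p=2$ it is the porous medium equation. The diffusion is slow if $q<p-1$ and fast if $q>p-1$.

B\"ogelein, Duzaar, Kinnunen and Scheven \cite{BDKS} proved for \eqref{trud}, also in the vectorial case, that $Du\in L^{p+\eps}_\loc$ if $F$ is integrable to a power larger than $p$ and $\max\{\frac{2n}{n+2},1\}<p<\frac{2n}{(n-2)_+}$. The gain $\eps$ comes from a reverse H\"older inequality, and it stays small however good $F$ is. This leaves the question whether the full Calder\'on--Zygmund property
\begin{equation}\label{CZ}
 F\in L^\sigma_\loc\quad\Longrightarrow\quad Du\in L^\sigma_\loc\qquad\text{for every }\sigma\in(p,\infty)
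\end{equation}
survives the double nonlinearity.

Our main result, Theorem~\ref{thm:T}, is that \eqref{CZ} holds for all weak solutions of \eqref{trud} and all $p>1$, with an estimate of the same form as for the heat equation. Theorem~\ref{thm:F} gives \eqref{CZ} for non-negative solutions of \eqref{gen} whenever
\[
 p<q+1<p^*:=\frac{np}{(n-p)_+}.
\]
Both rest on Theorem~\ref{thm:transfer}, which covers every pair $(p,q)$ with $q+1<p^*$, slow diffusion included. It says that $Du$ inherits the integrability of $F$ up to the exponent that the homogeneous equation allows. Theorem~\ref{thm:sharp} shows that the bound $p^*$ is optimal, and that \eqref{CZ} can fail for sign-changing solutions in the fast diffusion range. Our proofs use truncations and are confined to scalar equations.

Three obstacles separate \eqref{gen} from the case $q=1$. First, testing the difference of two equations with the difference of the solutions produces a time term without a sign. The usual comparison estimate is therefore unavailable, and we argue by compactness instead. Second, the intrinsic geometry involves both $u$ and $Du$, as was discovered in \cite{BDKS}. At the gradient level $\lambda$ we use cylinders of radius $r$ and height
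\[
 \lambda^{2-p}\big(|u(z')|+\lambda r\big)^{q-1}r^2,
\]
where $z'$ is a nearby point at which the strong maximal functions of $Du$ and $F$ are controlled by $\lambda$. On the set of such points $u$ satisfies a Lipschitz condition, and this gives the covering property directly. Third, where $|u|$ is large compared with $\lambda r$, a blow-up leads to the $p$-Laplace equation. For $p<\frac{2n}{n+2}$ this equation has unbounded solutions. However, the strong maximal function also controls arbitrarily long cylinders. Lemma~\ref{lem:ancient} turns this information into a supremum bound, by means of a truncation level that comes down from infinity as time increases from $-\infty$. This is why no lower bound on $p$ appears.

We also need a gradient bound for the homogeneous equation. For non-negative solutions such bounds are due to B\"ogelein, Duzaar, Gianazza, Liao and Scheven, for $q=p-1$ in \cite{BDGLS3} and for $p-1<q<\frac{n(p-1)}{(n-p)_+}$ in \cite{BDGLS1,BDGLS2}; see also \cite{LPS}. Since these results cover neither signed solutions nor our whole range of $q$, we give a proof in Section~\ref{sec:hom}. It uses the method of Ishii and Lions \cite{IL} to estimate the product of the two phases, in the spirit of \cite{ACF}. It also uses a local variant of the monotonicity of Rayleigh quotients under fast diffusion \cite{BH}, and an alternative of the kind introduced for two-phase problems in \cite{DS}.

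Nonlinear Calder\'on--Zygmund theory begins with Iwaniec \cite{Iw} and DiBenedetto and Manfredi \cite{DM}. The approach through approximation and level sets, which we follow, is due to Caffarelli and Peral \cite{CP}. For parabolic $p$-Laplace systems with $p>\frac{2n}{n+2}$, higher integrability was proved by Kinnunen and Lewis \cite{KL1}, and \eqref{CZ} by Acerbi and Mingione \cite{AM}. A compactness argument for coefficients that depend on $u$ in a non-degenerate way is in \cite{Ng}, and the range $p\le\frac{2n}{n+2}$ is treated for large $\sigma$ in \cite{CNZ}. For $q\ne1$, higher integrability was obtained first for $p=2$ in \cite{GS,BDKoS}, and then for doubly nonlinear problems in \cite{BDKS,SS,BDS,MSS,Li}. We know of no earlier result of the type \eqref{CZ} with $p\ne2$ and $q\ne1$. The use of the strong maximal function and of a Whitney covering is borrowed from the parabolic Lipschitz truncation \cite{KL2}. The convergence of gradients is proved by the truncation method of \cite{BM,BDGO}.

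\section{Notation and the main results}

\subsection{Notation}
Points of $\R^{n+1}$ are written $z=(x,t)$, and $u(t):=u(\cdot,t)$. A cylinder is the product of an open ball and a bounded open interval. We put
\[
 Q_\rho(z_o):=B_\rho(x_o)\times(t_o-\rho^{q+1},t_o+\rho^{q+1}),\qquad C_\rho:=B_\rho\times(-\rho,\rho),
\]
and omit the center when it is clear. The mean value of $f$ over a set $E$ is $(f)_E=\fint_Ef$. Further,
\[
 \beta(s):=|s|^{q-1}s,\qquad \A(\xi):=|\xi|^{p-2}\xi,\qquad q_-:=\min\{1,q\},\qquad q_+:=\max\{1,q\},
\]
$\Delta_pv:=\Div\A(Dv)$, and $T_\eps(s):=\max\{-\eps,\min\{s,\eps\}\}$. We read $p^*=\infty$ if $p\ge n$.

\subsection{Assumptions and the main results}
We allow a coefficient and consider
\begin{equation}\label{eq}
 \partial_t\beta(u)-\Div\big(a(x,t)\A(Du)\big)=\Div\A(F)\quad\text{in }\Omega_T.
\end{equation}
As in \cite{AM}, the coefficient is measurable and of vanishing mean oscillation:
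\begin{equation}\label{vmo}
 0<\nu\le a\le L,\qquad \lim_{\rho\downarrow0}\mathfrak v(\rho)=0,\quad\text{where }\ \mathfrak v(\rho):=\sup_C\fint_C|a-(a)_C|\dz .
\end{equation}
The supremum is over all cylinders $C\subset\Omega_T$ of diameter at most $\rho$.

\begin{definition}
Let $F\in L^p_\loc(\Omega_T,\R^n)$. A \emph{weak solution} of \eqref{eq} is a function $u\in L^{q+1}_\loc(\Omega_T)\cap L^p_\loc(0,T;W^{1,p}_\loc(\Omega))$ that satisfies \eqref{eq} in the sense of distributions.
\end{definition}

\begin{theorem}\label{thm:T}
Let $p>1$, $q=p-1$ and $p<\sigma<\infty$, and assume \eqref{vmo}. If $u$ is a weak solution of \eqref{eq} and $F\in L^\sigma_\loc(\Omega_T,\R^n)$, then $Du\in L^\sigma_\loc(\Omega_T,\R^n)$. For every $Q_{2R}\Subset\Omega_T$ with $R\le1$ we have
\[
 \fint_{Q_R}|Du|^\sigma\dz\le c\bigg[\fint_{Q_{2R}}\frac{|u|^p}{R^p}\dz\bigg]^{\frac\sigma p}+c\fint_{Q_{2R}}|F|^\sigma\dz,
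\]
where $c=c(n,p,\sigma,\nu,L,\mathfrak v)$.
\end{theorem}

If $a$ is constant, scaling removes the restriction $R\le1$. Letting $R\to\infty$, we obtain $\|Du\|_{L^\sigma}\le c\|F\|_{L^\sigma}$ for solutions $u\in L^p(\R^{n+1})$ of \eqref{trud} in the whole space. For $q\ne p-1$ the estimate has a scaling deficit. We let
\[
 \cE:=\fint_{Q_{2R}}\bigg[\frac{|u|^{q+1}}{R^{q+1}}+\frac{|u|^p}{R^p}\bigg]\dz+\bigg[\fint_{Q_{2R}}|F|^\sigma\dz\bigg]^{\frac p\sigma},\qquad
 d:=\frac{p(q+1)}{p(q+1)+n(p-q-1)}.
\]

\begin{theorem}\label{thm:F}
Let $1<p<q+1<p^*$ and $p<\sigma<\infty$, and assume \eqref{vmo}. If $u$ is a non-negative weak solution of \eqref{eq} and $F\in L^\sigma_\loc(\Omega_T,\R^n)$, then $Du\in L^\sigma_\loc(\Omega_T,\R^n)$. For every $Q_{2R}\Subset\Omega_T$ with $R\le1$ we have
\begin{equation}\label{main}
 \fint_{Q_R}|Du|^\sigma\dz\le c\,\Big[\cE^{\frac1{q+1}}+\cE^{\frac dp}\Big]^{\sigma-p}\cE,
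\end{equation}
where $c=c(n,p,q,\sigma,\nu,L,\mathfrak v)$.
\end{theorem}

The homogeneous equation
\begin{equation}\label{hom}
 \partial_t\beta(v)=\Delta_pv
\end{equation}
is invariant under the scalings
\begin{equation}\label{scal}
 v\mapsto H^{-1}v\big(x_o+\rho x,\,t_o+H^{q+1-p}\rho^pt\big),\qquad H,\rho>0.
\end{equation}
We call $\sigma_o\in(p,\infty)$ a \emph{regularity exponent} if there is a constant $c_o$ such that every weak solution of \eqref{hom} in $Q_2$ with $|v|\le1$ satisfies $\iint_{Q_1}|Dv|^{\sigma_o}\dz\le c_o$. If this is required only for $0\le v\le1$, we speak of a regularity exponent \emph{for non-negative solutions}.

\begin{theorem}\label{thm:transfer}
Let $p>1$ and $q>0$ satisfy $q+1<p^*$, and assume \eqref{vmo}. Let $\sigma_o$ be a regularity exponent and $p<\sigma<\sigma_o$. Then the conclusions of Theorem~\ref{thm:F} hold for every weak solution of \eqref{eq} with $F\in L^\sigma_\loc(\Omega_T,\R^n)$, with $c$ depending also on $\sigma_o$ and $c_o$. If $\sigma_o$ is a regularity exponent for non-negative solutions, they hold for every such solution that is non-negative.
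\end{theorem}

Conversely, \eqref{main} with $a=1$ and $F=0$ implies that $\sigma$ is a regularity exponent. So Theorem~\ref{thm:transfer} characterizes the range of validity of \eqref{main} up to its endpoint. We do not compute this endpoint for slow diffusion. It can be finite there: for $p=2$, $n\ge2$ and small $q$, the focusing solutions of \cite{AG,AGV} are homogeneous of a degree less than one.

\begin{theorem}\label{thm:sharp}
Let $a=1$ and $F=0$.
\begin{enumerate}
\item[(i)] If $q+1>p^*$, there is a non-negative weak solution with $Du\notin L^\sigma_\loc$ for large $\sigma$. If $q+1=p^*$ and $\sigma>p$, the norm $\|Du\|_{L^\sigma(Q_1)}$ of non-negative solutions admits no bound in terms of an upper bound for $\cE$.
\item[(ii)] If $n=p=2$ and $q$ is large, so that $p<q+1<p^*=\infty$, there is a sign-changing weak solution with $Du\notin L^\sigma_\loc$ for large $\sigma$.
\end{enumerate}
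\end{theorem}

\section{Auxiliary material}

Until the end of Section~\ref{sec:proof} we assume $q+1<p^*$, which is equivalent to $p>\frac{n(q+1)}{n+q+1}$. We can then fix $p_o$, $m$ and $\gamma>0$, depending only on $n,p,q$, such that
\begin{equation}\label{exps}
\begin{gathered}
 \max\{1,p-1\}<p_o<p,\qquad \max\{p,q+1\}<m<p_o^*,\\
 \gamma+p-1\le p_o,\qquad 2m\gamma\le m-q_+ .
\end{gathered}
\end{equation}

The strong maximal function $\mathcal Mf(z)$ is the supremum of $\fint_C|f|$ over all cylinders $C\ni z$. It is lower semicontinuous. It is dominated by the composition of the maximal operators in $x$ and in $t$, so $\mathcal M$ is bounded on $L^r(\R^{n+1})$ for $r>1$. We also need \cite[Lemma~6.1]{Gi}.

\begin{lemma}\label{lem:iter}
Let $\phi\colon[1,\frac32]\to[0,\infty)$ be bounded and $K,\kappa>0$. If $\phi(r)\le\frac12\phi(s)+K(s-r)^{-\kappa}$ whenever $r<s$, then $\phi(1)\le c(\kappa)K$.
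\end{lemma}

Increments of $\beta$ are measured by $\omega(k,\rho):=(|k|+\rho)^{q-1}\rho$. With constants depending only on $q$, and in \eqref{om3} also on $K$, we have
\begin{gather}
 |\beta(k+s)-\beta(k)|\approx\omega(k,|s|),\label{om1}\\
 \theta^{q_-}\omega(k,\rho)\le\omega(k,\theta\rho)\le\theta^{q_+}\omega(k,\rho)\quad\text{for }\theta\ge1,\label{om2}\\
 \omega(k,\rho)\approx\omega(k',\rho)\quad\text{if }|k-k'|\le K\rho.\label{om3}
\end{gather}
Here \eqref{om1} is \cite[Lemma~3.2]{BDKS}, and \eqref{om2} holds because $\rho\,\partial_\rho\omega/\omega\in[q_-,q_+]$. Rescaling the equation around a value of $u$ leads to the functions
\[
 \beta_k(s):=\frac{\beta(k+s)-\beta(k)}{\omega(k,1)},\qquad b_k(\rho):=\frac{\omega(k,\rho)}{\omega(k,1)},\qquad k\in\R .
\]
We add $\beta_{\pm\infty}(s):=qs$ and $b_{\pm\infty}(\rho):=\rho$. Then $\beta_0=\beta$, $|\beta_k(s)|\approx b_k(|s|)$, $b_k(1)=1$, and $b_k$ satisfies \eqref{om2}. If $k_j\to k$ in $[-\infty,\infty]$, then $\beta_{k_j}\to\beta_k$ locally uniformly and in $C^1_\loc(\R\setminus\{-k\})$. \emph{No constant below depends on $k$.}

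\begin{lemma}\label{lem:slice}
Let $B$ be a ball of radius $\rho$. Suppose that $\fint_B|Dw|^{p_o}\dx\le(K\lambda)^{p_o}$ and $|\mu-(w)_B|\le K\lambda\rho$. Then $\fint_B|\beta(w)-\beta(\mu)|\dx\le c\,\omega(\mu,\lambda\rho)$, where $c=c(n,p,q,K)$.
\end{lemma}

\begin{proof}
By \eqref{om1} and \eqref{om2} the integrand is at most $c\,\omega(\mu,\lambda\rho)(1+\frac{|w-\mu|}{\lambda\rho})^{q_+}$. As $q_+<p_o^*$, the Sobolev--Poincar\'e inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:interp}
For every $e>0$ there is an integer $J\ge2$ with the following property. If $B$ is a ball, $\zeta\in C_0^\infty(B,[0,1])$ and $\eps>0$, then all $w\in W^{1,p}_\loc(B)$ satisfy
\[
 \|\zeta^{J-1}w\|_{L^p}\le\eps\|\zeta^JDw\|_{L^p}+c\,\|w\|_{L^e(B)}
\]
with $c$ independent of $w$.
\end{lemma}

\begin{proof}
Choose $J$ with $\frac1m+\frac1{Je}\le\frac1p$. H\"older's inequality bounds the left-hand side by $c\|\zeta^Jw\|_{L^m}^{1-1/J}\|w\|_{L^e}^{1/J}$. By Sobolev's inequality, $\|\zeta^Jw\|_{L^m}\le c\|\zeta^JDw\|_{L^p}+c\|\zeta^{J-1}w\|_{L^p}$. Now apply Young's inequality and absorb the last term.
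\end{proof}

The next lemma collects the regularity results that we take from the literature. The sources assume continuity in time, which is automatic for bounded solutions; see the remarks after Lemma~\ref{lem:chain}.

\begin{lemma}\label{lem:known}
Let $p>1$.
\begin{enumerate}
\item[(i)] Let $w$ be a weak solution of $\partial_tw=\Div(\mathfrak a(w)\A(Dw))$ in $C_2$, where $|w|\le K$, $K^{-1}\le\mathfrak a\le K$ and $|\mathfrak a'|\le K$. Then $|Dw|\le c(n,p,K)$ in $C_1$.
\item[(ii)] Let $q=p-1$. Bounded weak solutions of \eqref{hom} are continuous. There are $\alpha\in(0,\frac12)$ and $c$, depending on $n$ and $p$, such that a solution in $C_2$ with $|v|\le1$ satisfies $|v(x,t)-v(y,t)|\le c|x-y|^{2\alpha}$ in $\overline{C_1}$.
\item[(iii)] Let $q=p-1$. A continuous non-negative weak solution of \eqref{hom} in $\R^{n+1}$ with $v(0,0)=0$ vanishes for all $t\le0$.
\item[(iv)] Let $q>p-1$, and let $v\ge0$ be a locally bounded weak solution of \eqref{hom} in $\R^{n+1}$. For $\alpha\in(0,1)$ there are $\delta,\eta>0$, depending on $n,p,q,\alpha$, with the following property. If $|\{v(t_o)\ge M\}\cap K_\rho|\ge\alpha|K_\rho|$ for a cube $K_\rho$, then $v\ge\eta M$ in $K_{2\rho}\times(t_o+\frac\theta2,t_o+\theta]$, where $\theta=\delta M^{q+1-p}\rho^p$.
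\end{enumerate}
\end{lemma}

In (i), $w$ is locally H\"older continuous by \cite[Chapters III and IV, Theorem~1.1]{DB}. Hence so is $\mathfrak a(w)$, and the gradient bound is \cite[Theorem~1.1]{BDGLS2}. Part (ii) is \cite[Theorem~1.1]{BDL}. Part (iii) follows from Harnack's inequality \cite{Tr,KK,BDL}; see also \cite[\S2]{BDGLS3}. Part (iv) is the expansion of positivity stated in \cite[\S1.3]{BDGLS1}.

\section{Energy bounds}

In this section $\cU$ is a cylinder and $k\in[-\infty,\infty]$. We call $h=h(z,s)\in C^1(\cU\times\R)$ \emph{admissible} if it is bounded together with its first derivatives, is non-decreasing in $s$, and vanishes for $z$ outside a compact subset of $\cU$. We write
\[
 \cB_h(z,r):=\int_0^rh(z,s)\,\d\beta_k(s).
\]
The following chain rule is a version of the one of Alt and Luckhaus \cite{AL}.

\begin{lemma}\label{lem:chain}
Suppose that $u,Du\in L^p_\loc$, $\beta_k(u)\in L^1_\loc$, $\bS\in L^{p'}_\loc$ and $\partial_t\beta_k(u)=\Div\bS$ in $\cU$. Then for every admissible $h$,
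\begin{equation}\label{chain}
 \iint\big[\partial_sh(z,u)\,\bS\cdot Du+\bS\cdot D_xh(z,u)\big]\dz=\iint\cB_{\partial_th}(z,u)\dz .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi=h(\cdot,u)$ and test with $\varphi_\tau(t)=\frac1\tau\int_t^{t+\tau}\varphi(t')\,\d t'$. By monotonicity, $h(z,r)(\beta_k(r)-\beta_k(r'))\ge\cB_h(z,r)-\cB_h(z,r')$. For small $\tau>0$ this gives
\begin{align*}
 \iint\bS\cdot D\varphi_\tau\dz&=-\iint\frac{\beta_k(u(t))-\beta_k(u(t-\tau))}\tau\,\varphi\dz\\
 &\le\iint\frac{\cB_h(x,t+\tau,u(z))-\cB_h(x,t,u(z))}\tau\dz.
\end{align*}
For $\tau<0$ the inequality is reversed. Let $\tau\to0$ from both sides.
\end{proof}

For $h=\phi(z)g(s)$ the identity says that, in the sense of distributions,
\begin{equation}\label{renorm}
 \partial_t\cB_g(u)-\Div\big(g(u)\bS\big)=-g'(u)\,\bS\cdot Du .
\end{equation}
By linearity and approximation this extends to $g\in C^1_0(\R)$ and to piecewise linear $g$. Unbounded $g$ are reached by truncation when the terms are integrable. For \eqref{eq} we have $\bS=a\A(Du)+\A(F)$, so that $\bS\cdot Du\ge\frac\nu2|Du|^p-c|F|^p$. The choice $g(s)=s$ gives, for spatial cut-off functions $\eta$, the energy estimate
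\begin{equation}\label{energy}
 \tfrac q{q+1}\frac{\d}{\d t}\int|u|^{q+1}\eta^p\dx+\frac\nu4\int|Du|^p\eta^p\dx\le c\int\big[|u|^p|D\eta|^p+|F|^p\eta^p\big]\dx .
\end{equation}

If $u$ is bounded, we may also take $h=\phi(z)(s-\psi(x))$ and let $\psi$ tend to $u(t_o)$. For a.e.~$t_o<t$ this yields
\[
 \int\eta\int_{u(t_o)}^{u(t)}(s-u(t_o))\,\d\beta_k(s)\dx\le c\int_{t_o}^t\!\int_{\operatorname{spt}\eta}\big[1+|\bS|^{p'}+|Du|^p+|Du(t_o)|^p\big]\dz .
\]
Given $t_1$ and $\tau$, choose $t_o\in(t_1-\tau,t_1)$ such that $\int|Du(t_o)|^p\dx$ does not exceed its mean over that interval. For $t\in(t_1,t_1+\tau)$ the right-hand side then tends to zero with $\tau$, locally uniformly in $t_1$. So bounded solutions are continuous in time with values in $L^r_\loc$ for every $r<\infty$.

We now consider, for a constant $a_o\in[\nu,L]$, the equation
\begin{equation}\label{homk}
 \partial_t\beta_k(v)=a_o\Delta_pv .
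\end{equation}
Note that $-v$ solves the same equation with $-k$ in place of $k$.

\begin{lemma}\label{lem:DG}
There are $r_o,\kappa\ge1$, depending on $n,p,q$, with the following property. Let $v$ be a weak solution of \eqref{homk} in $C_{2\rho}$ with $\|v\|_{L^{r_o}(C_{2\rho})}\le K$, and let $l\in\R$ and $\theta\in(0,1]$. If
\[
 |\{v>l\}\cap C_{2\rho}|\le c^{-1}(1+|l|)^{-\kappa},
\]
where $c=c(n,p,q,\nu,L,K,\rho,\theta)$, then $v\le l+\theta$ in $C_\rho$.
\end{lemma}

\begin{proof}
Put $\theta_i=2^{-i-2}\theta$, $l_0=l$, $l_{i+1}=l_i+2\theta_i$, $\rho_i=(1+2^{-i})\rho$ and $Y_i=|\{v>l_i\}\cap C_{\rho_i}|$. We use \eqref{renorm} with $g=(s-l_i)_+$. The primitive $\int_{l_i}^vg\,\d\beta_k$ is at most $c(1+|l|+|v|)^{1+q_+}$. By \eqref{om1} and \eqref{om2}, it is at least $c^{-1}\theta_i^{1+q_+}(1+|l|)^{-|q-1|}$ where $v>l_i+\theta_i$. With $\rho_i'=\frac12(\rho_i+\rho_{i+1})$ and H\"older's inequality we obtain
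\[
 \sup_{|t|<\rho_i'}\big|\{v(t)>l_i+\theta_i\}\cap B_{\rho_i'}\big|+\iint_{C_{\rho_i'}}|D(v-l_i)_+|^p\dz\le c^{i+1}(1+|l|)^{\kappa_1}Y_i^{1-\frac{p+q_+}{r_o}} .
\]
Let $w=\zeta\,T_{\theta_i}((v-l_i-\theta_i)_+)$, where $\zeta$ is a cut-off function between $B_{\rho_{i+1}}$ and $B_{\rho_i'}$. On each time slice, $\int|w|^p\le c|\{w\ne0\}|^{p/n}\int|Dw|^p$. Hence
\[
 Y_{i+1}\le c^{i+1}(1+|l|)^{\kappa_2}\,Y_i^{(1-\frac{p+q_+}{r_o})(1+\frac pn)} .
\]
Here $\kappa_1$ and $\kappa_2$ depend only on $n,p,q$. For large $r_o$ the last exponent exceeds one, and then $Y_i\to0$ under a condition of the stated form.
\end{proof}

In our blow-up argument the gradients are bounded only in $L^{p_o}$. We therefore call $v$ an \emph{entropy solution} of \eqref{homk} if $v,Dv\in L^{p_o}_\loc$, $\beta_k(v)\in L^1_\loc$, the equation holds in the sense of distributions, and for every admissible $h$,
\begin{equation}\label{entropy}
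 a_o\iint\big[\partial_sh(z,v)|Dv|^p+\A(Dv)\cdot D_xh(z,v)\big]\dz\le\iint\cB_{\partial_th}(z,v)\dz .
\end{equation}

\begin{lemma}\label{lem:comp}
Let $u_j$ be weak solutions of $\partial_t\beta_{k_j}(u_j)=\Div\bS_j$ in $\cU$, where $\bS_j=a_j\A(Du_j)+\A(F_j)$ and $\nu\le a_j\le L$. Assume that $k_j\to k$, that $a_j$ tends to a constant $a_o$ in $L^1(\cU)$, and that $F_j\to0$ in $L^p(\cU)$. Assume also that $u_j$ and $Du_j$ are bounded in $L^{p_o}(\cU)$ and that the functions $\beta_{k_j}(u_j)$ are equi-integrable. Then, for a subsequence, $u_j\to v$ and $Du_j\to Dv$ a.e., where $v$ is an entropy solution of \eqref{homk}.
\end{lemma}

\begin{proof}
We pass to subsequences without comment. By the gradient bound and equi-integrability, spatial translation of $\beta_{k_j}(u_j)$ is continuous in $L^1_\loc$, uniformly in $j$. By the equation, any fixed spatial mollification of $\beta_{k_j}(u_j)$ is bounded in $W^{1,1}_\loc$ with respect to $(x,t)$. So $\beta_{k_j}(u_j)$ converges in $L^1_\loc$ and a.e. Consequently $u_j\to v$ a.e., and $Du_j\rightharpoonup Dv$ in $L^{p_o}$.

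Let $0\le\phi\in C_0^\infty(\cU)$, $l\in\R$ and $\eps>0$. For $g=T_\eps(\cdot-l)$ we have $|\cB_g|\le\eps|\beta_{k_j}|$, and \eqref{renorm} gives
\begin{equation}\label{strip}
 \limsup_{j\to\infty}\iint_{\{|u_j-l|<\eps\}}\phi|Du_j|^p\dz\le c\,\eps
\end{equation}
with $c$ independent of $\eps$. Thus $DT_M(u_j)$ is bounded in $L^p_\loc$ for each $M$. Moreover, $Du_j\to0=Dv$ in measure on $\{v=l\}$. If $k$ is finite, this takes care of the set $\{v=-k\}$.

Next let $0\le g\in C^1_0((-M,M)\setminus\{-k\})$, and put
\[
 w_j=\int_0^{u_j}g\,\d\beta_{k_j},\qquad \chi_j=g(u_j)\bS_j,\qquad e_j=g(u_j)\beta_{k_j}'(u_j),\qquad \xi=DT_M(v).
\]
Then $w_j\to w=\cB_g(v)$ and $e_j\to e=g(v)\beta_k'(v)$ boundedly a.e., and $\chi_j\rightharpoonup\chi$ in $L^{p'}_\loc$. Also
\begin{equation}\label{Dw}
 D(w_j-w)=e_j(Du_j-\xi)+(e_j-e)\xi,
\end{equation}
and the last term tends to zero in $L^p_\loc$. By \eqref{renorm} and \eqref{strip}, $\partial_t(w_j-w)-\Div(\chi_j-\chi)$ is a locally bounded sequence of measures. We mollify this relation in $(x,t)$, multiply by $\phi$ times $T_\eps$ of the mollified difference, and remove the mollification. The result is
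\[
 \iint\phi\,(\chi_j-\chi)\cdot DT_\eps(w_j-w)\dz\le c\,\eps .
\]
Since $DT_\eps(w_j-w)\rightharpoonup0$ in $L^p_\loc$, we may replace $\chi$, up to an error that vanishes as $j\to\infty$, by the strongly convergent sequence $g(u_j)(a_j\A(\xi)+\A(F_j))$. With \eqref{Dw} we obtain
\[
 \limsup_{j\to\infty}\iint_{\{|w_j-w|<\eps\}}\phi\,g(u_j)e_j\big(\A(Du_j)-\A(\xi)\big)\cdot(Du_j-\xi)\dz\le c\,\eps .
\]
The integrand is non-negative, and $|\{|w_j-w|\ge\eps\}|\to0$. As $\eps$ is arbitrary, the integrand tends to zero in measure. By strict monotonicity, $Du_j\to Dv$ in measure on $\{g(v)>0\}$. Varying $g$, we get convergence in measure on $\cU$, and a.e.~for a subsequence.

Since $p_o>p-1$, Vitali's theorem gives $\bS_j\to a_o\A(Dv)$ in $L^1$, so \eqref{homk} holds. Finally we let $j\to\infty$ in \eqref{chain}. We use Fatou's lemma for $\partial_sh(z,u_j)(\bS_j\cdot Du_j+c|F_j|^p)\ge0$ and Vitali's theorem for the other two terms. This proves \eqref{entropy}.
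\end{proof}

\section{Gradient bounds for the homogeneous equation}\label{sec:hom}

In this section $v$ is a weak solution of \eqref{hom}, and we assume that
\begin{equation}\label{cases}
 \text{either}\quad q=p-1,\qquad\text{or}\quad p<q+1<p^*\ \text{ and }\ v\ge0 .
\end{equation}

\begin{proposition}\label{prop:lip}
Assume \eqref{cases}. If $|v|\le1$ in $C_2$, then $|Dv|\le c(n,p,q)$ in $C_{1/8}$.
\end{proposition}

By \eqref{scal} and a covering argument, every $\sigma_o\in(p,\infty)$ is then a regularity exponent for the solutions in \eqref{cases}. So Theorems~\ref{thm:T} and~\ref{thm:F} follow from Proposition~\ref{prop:lip} and Theorem~\ref{thm:transfer}. For the former, note that $d=1$ when $q=p-1$.

\subsection{The case $q=p-1$}
We show that the two phases cannot both be steep.

\begin{lemma}\label{lem:two}
Let $q=p-1$ and $|v|\le1$ in $C_2$. Then
\[
 v_+(x,t)\,v_-(y,t)\le c(n,p)\,|x-y|^2\qquad\text{for all }(x,t),(y,t)\in C_{1/4}.
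\]
\end{lemma}

\begin{proof}
\emph{Step 1: a viscosity inequality.} Suppose that $\phi\in C^2$ touches $v$ from above at a point where $v>0$ and $D\phi\ne0$. We claim that $\partial_t\beta(\phi)\le\Delta_p\phi$ there. If not, we make the contact strict and lower $\phi$ slightly. This gives a cylinder $\cU$ on which $v,\phi>0$, $D\phi\ne0$ and $\partial_t\beta(\phi)>\Delta_p\phi$, and such that $\emptyset\ne\{v>\phi\}\Subset\cU$. Let $H_j$ be smooth and non-decreasing, with $H_j=0$ on $(-\infty,0]$ and $H_j=1$ on $[1/j,\infty)$. We use \eqref{chain} with $H_j(s-\phi(z))$, multiplied by a cut-off function that equals one near the closure of $\{v>\phi\}$. By the monotonicity of $\A$,
\begin{align*}
 -\iint H_j(v-\phi)\Delta_p\phi\dz&\le\iint\A(Dv)\cdot D[H_j(v-\phi)]\dz\\
 &=-\iint\partial_t\phi\int_\phi^vH_j'(s-\phi)\beta'(s)\,\d s\dz .
\end{align*}
In the limit, $\iint_{\{v>\phi\}}(\partial_t\beta(\phi)-\Delta_p\phi)\dz\le0$, a contradiction.

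Consequently $\log v_+$ and $\log v_-$, where they are finite, satisfy
\begin{equation}\label{logeq}
 (p-1)\partial_tw\le\tr\big(\Sigma(Dw)^2D^2w\big)+(p-1)|Dw|^p
\end{equation}
in the viscosity sense, for test functions with non-zero gradient. Here
\[
 \Sigma(\xi):=|\xi|^{\frac{p-2}2}\Big[I+\big(\sqrt{p-1}-1\big)\frac{\xi\otimes\xi}{|\xi|^2}\Big].
\]

\emph{Step 2: the maximum point.} Let $\alpha$ be as in Lemma~\ref{lem:known}(ii). Put $f(r)=r-\frac18r^{1+\alpha}$, so that $\frac12\le f'\le1$ on $[0,\frac32]$. For $\eps>0$ let
\[
 \Psi(r)=2\log(\eps+f(r)),\qquad \zeta(x,t)=(\tfrac14-|x|^2)(1-t^2),\qquad\psi=-\tfrac8\alpha\log\zeta .
\]
It suffices to bound, independently of $\eps$, the maximum of
\[
 \Gamma(x,y,t):=\frac{\zeta(x,t)^{8/\alpha}\,v_+(x,t)\,v_-(y,t)}{(\eps+f(|x-y|))^2}\qquad\text{on }\overline{B_{1/2}}\times\overline{B_1}\times[-1,1].
\]
Assume $\max\Gamma\ge1$ and let $(x,y,t)$ be a maximum point. Then $r:=|x-y|>0$ and $\max\Gamma\le4r^{-2}$. So we need a lower bound for $r$, and we may assume that $r$ is small. In particular the maximum point is interior.

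Put $P=\Psi'(r)$ and $e=\frac{x-y}r$. Then $1\le(\eps+f(r))P\le2$. By H\"older continuity, $v_+(x,t)v_-(y,t)\le cr^{4\alpha}$. Thus $\Gamma\ge1$ implies $\eps+f(r)\le cr^{2\alpha}$, and also $\zeta^{8/\alpha}\ge r^2/4$. Therefore
\begin{equation}\label{sizes}
 c^{-1}r^{-2\alpha}\le P\le\frac4r,\qquad|D\psi|+|\partial_t\psi|\le c\,r^{-\frac\alpha4},\qquad|D^2\psi|\le c\,r^{-\frac\alpha2}.
\end{equation}
For small $r$ we get $P\ge1$ and $|D\psi|\le P/2$.

\emph{Step 3: the differential inequality.} We define
\[
 Z=\Psi''(r)\,e\otimes e+\tfrac Pr(I-e\otimes e),\quad\Sigma_1=\Sigma(Pe+D\psi),\quad\Sigma_2=\Sigma(Pe)(I-2e\otimes e).
\]
We claim that at a suitable maximum point
\begin{equation}\label{IL}
 (p-1)\partial_t\psi\le\tr\big[(\Sigma_1-\Sigma_2)^\top Z(\Sigma_1-\Sigma_2)+\Sigma_1^2D^2\psi\big]+(p-1)\big[|Pe+D\psi|^p+P^p\big].
\end{equation}
To see this, maximize
\[
 (\log v_+-\psi)(x,t)+\log v_-(y,s)-\Psi(|x-y|)-j(t-s)^2 .
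\]
As $j\to\infty$, a subsequence of the maximum points converges to a maximum point of $\Gamma$. At each of them we apply the theorem on sums \cite[Theorem~3.2]{CIL} in the variables $(x,t)$ and $(y,s)$. For every $\kappa>0$ it provides limiting superjets of the two functions with spatial gradients $\pm Pe$, with opposite time derivatives, and with spatial Hessians $X,Y$ such that
\[
 X\xi\cdot\xi+Y\xi'\cdot\xi'\le(Z+2\kappa Z^2)(\xi-\xi')\cdot(\xi-\xi')\qquad\text{for all }\xi,\xi'\in\R^n.
\]
We add the two inequalities \eqref{logeq} and insert the columns of $\Sigma_1$ and $\Sigma_2$ for $\xi$ and $\xi'$. Note that $\Sigma_2\Sigma_2^\top=\Sigma(-Pe)^2$. Letting $\kappa\to0$ and then $j\to\infty$ proves \eqref{IL}.

Now $\Sigma_1-\Sigma_2=P^{\frac{p-2}2}\big(2\sqrt{p-1}\,e\otimes e+O(|D\psi|/P)\big)$ and $|Z|\le cP/r$. We divide \eqref{IL} by $(p-1)P^{p-2}$ and use $P^{2-p}\le P$. This gives
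\[
 -\big(4\Psi''+2P^2\big)\le c\Big[\frac{|D\psi|}r+|D^2\psi|+P|\partial_t\psi|\Big].
\]
The left-hand side equals $-8f''/(\eps+f)\ge c^{-1}r^{\alpha-1}P$. With \eqref{sizes} we conclude that $1\le c\,(r^{\frac34\alpha}+r^{1-\frac32\alpha})$, which is the required lower bound for $r$.
\end{proof}

\subsection{The case $p<q+1<p^*$}
Here the difficulty is extinction in finite time. The next lemma gives an almost optimal rate for it.

\begin{lemma}\label{lem:ext}
Let $q+1>p$, $0\le v\le4$ in $Q_4$, and $v(0)=0$. For every $\theta<\frac{q+1}{q+1-p}$,
\[
 \int_{B_1}v(t)^{q+1}\dx\le c(n,p,q,\theta)\,|t|^\theta\qquad\text{for }-1<t<0 .
\]
\end{lemma}

\begin{proof}
Let $\ell(t)=|t|^{1/(q+1-p)}$. For $g(s)=-(s+\kappa)^{1-p}$, \eqref{renorm} and Young's inequality give $\frac\d{\d t}\int\cB_g(v)\eta^p\le\int|D\eta|^p$ for any cut-off function $\eta$. We integrate over $(t,0)$ and let $\kappa\downarrow0$. Since $-\cB_g(v)\to\frac q{q+1-p}v^{q+1-p}$, we find
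\begin{equation}\label{low}
 \|v(t)\|_{L^{q+1-p}(B_2)}\le c\,\ell(t).
\end{equation}

Now let $\eta=\zeta^J$, where $\zeta$ is a cut-off function between $B_1$ and $B_2$ and $J$ comes from Lemma~\ref{lem:interp} with $e=q+1-p$. Fix a small $\eps>0$, on which the constants may depend. Put $X(t)=\int v^{q+1}\eta^p\dx$. By Lemma~\ref{lem:interp} and \eqref{low} there is $K\ge1$ such that
\[
 p\|vD\eta\|_{L^p}\le\eps\,G(t),\qquad\text{where }\ G(t):=\|\eta Dv(t)\|_{L^p}+K\ell(t).
\]
From \eqref{renorm} with $g(s)=s$ we obtain
\[
 -\tfrac q{q+1}X'\ge\|\eta Dv\|_{L^p}^p-\eps G^p\ge(1-2\eps)G^p-c\,\ell^p .
\]
Since $\ell^p$ is a positive multiple of $-(\ell^{q+1})'$, there is a constant $K'$ such that $\bar X:=X+K'\ell^{q+1}$ satisfies
\begin{equation}\label{e1}
 -\tfrac q{q+1}\bar X'\ge(1-2\eps)G^p .
\end{equation}
Next we test \eqref{hom} on the time interval $(t,0)$ with the time-independent function $v(t)\eta^p$. Since $v(0)=0$, we get for a.e.~$t$
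\begin{equation}\label{e2}
 X(t)\le(1+\eps)\,G(t)I(t),\qquad\text{where }\ I(t):=\int_t^0G^{p-1}\,\d s .
\end{equation}
Note that $c^{-1}\ell^q\le I\le c$, the upper bound by \eqref{energy}.

We claim that $Y:=\bar X^{\frac q{q+1}}I^{4\eps-1}$ is bounded on $[-1,0)$. We have $Y\le c$ at $t=-1$ and at all times where $\eps X\le K'\ell^{q+1}$. At almost every other time, \eqref{e2} gives $\bar X\le(1+\eps)^2GI$, and \eqref{e1} yields
\[
 (\log Y)'\le\Big[1-4\eps-\frac{1-2\eps}{(1+\eps)^2}\Big]\frac{G^{p-1}}I\le0 .
\]
As $Y$ is locally absolutely continuous, $Y\le c$ follows. By H\"older's inequality and \eqref{e1}, $I\le c|t|^{\frac1p}\bar X^{\frac{p-1}p}$. Hence
\[
 \bar X^{\frac q{q+1}-(1-4\eps)\frac{p-1}p}\le c\,|t|^{\frac{1-4\eps}p}.
\]
The exponent on the left tends to $\frac{q+1-p}{p(q+1)}$ as $\eps\to0$, which proves the lemma.
\end{proof}

\subsection{Proof of the gradient bound}

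\begin{lemma}\label{lem:liou}
Assume \eqref{cases}. Let $v$ be a solution in $\R^{n+1}$ with $|v|\le R$ in $Q_R$ for all $R\ge1$, and with $v_+(x,t)v_-(y,t)=0$ for a.e.~$(x,y,t)$. Then either $v=0$, or one of $v$ and $-v$ has a positive lower bound near the origin.
\end{lemma}

\begin{proof}
We first show that $v(t_o)=0$ implies $v(t)=0$ for $t>t_o$. Because $v$ grows polynomially, we may take $\eta=\exp(-|x|/R)$ in \eqref{energy}. Then $X(t)=\int|v|^{q+1}\eta^p\dx$ satisfies
\[
 X'\le c\,R^{-p}\int|v|^p\eta^p\dx\le c\,R^{\,n\frac{q+1-p}{q+1}-p}\,X^{\frac p{q+1}},\qquad X(t_o)=0 .
\]
If $q+1=p$, Gronwall's lemma applies. If $q+1>p$, we integrate and let $R\to\infty$. The power of $R$ is negative because $q+1<p^*$.

Let $q=p-1$, so that $v$ is continuous. By the first step, the times with $v(t)\ne0$ form an interval. It is the disjoint union of the open sets where $v_+(t)\ne0$ and where $v_-(t)\ne0$. So $v$ has one sign. If $v(0,0)=0$, then $v=0$ by Lemma~\ref{lem:known}(iii) and the first step.

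Let $q>p-1$. If $v(0)\ne0$, continuity in time gives $M$, $\alpha$ and a cube $K_\rho$ centered at the origin with $|\{v(t)\ge M\}\cap K_\rho|\ge\alpha|K_\rho|$ for all $t$ near zero. After decreasing $M$, the number $\theta$ in Lemma~\ref{lem:known}(iv) is so small that we can take $t_o=-\frac34\theta$. This gives the lower bound. If $v(0)=0$, we apply Lemma~\ref{lem:ext} to $R^{-1}v(Rx,R^{q+1}t)$. For $t<0$ and large $R$ it yields
\[
 \int_{B_R}v(t)^{q+1}\dx\le c\,R^{\,n+q+1-\theta(q+1)}|t|^\theta .
\]
The condition $q+1<p^*$ is equivalent to $\frac{(q+1)^2}{q+1-p}>n+q+1$. So we can choose $\theta$ such that the power of $R$ is negative, and $v=0$ follows.
\end{proof}

\begin{lemma}\label{lem:alt}
There is $\eps=\eps(n,p,q)\in(0,\frac12)$ with the following property. Assume \eqref{cases}, that $|v|\le R$ in $Q_R$ for $1\le R\le\frac1\eps$, and that $v_+(x,t)v_-(y,t)\le\eps|x-y|^2$ in $Q_{1/\eps}$. Then either $|v|\le\frac12$ in $Q_1$, or one of $v$ and $-v$ is at least $\eps$ in $C_\eps$.
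\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_j$ with $\eps_j\to0$. By \eqref{energy} and Lemma~\ref{lem:comp}, a subsequence converges a.e.~to a function $v$ as in Lemma~\ref{lem:liou}. If $v=0$, we apply Lemma~\ref{lem:DG} to $\pm v_j$ with $l=\theta=\frac14$. This shows $|v_j|\le\frac12$ in $Q_1=C_1$ for large $j$. Otherwise we have, say, $v\ge4\theta$ in $C_{2\rho}$ for some $\theta,\rho\in(0,1)$. Then Lemma~\ref{lem:DG}, applied to $-v_j$ with $l=-2\theta$, shows $v_j\ge\theta$ in $C_\rho$ for large $j$. Both conclusions contradict the choice of $v_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lip}]
For $z_o\in C_{1/8}$, $\rho>0$ and $i\ge0$ put
\[
 v_i(x,t):=2^iv\big(x_o+2^{-i}\rho x,\ t_o+2^{-i(q+1)}\rho^pt\big).
\]
These functions solve \eqref{hom}. By Lemma~\ref{lem:two}, or because $v_-=0$, we can fix $\rho=\rho(n,p,q)$ such that $v_0$ satisfies the hypotheses of Lemma~\ref{lem:alt}. If $v_i$ satisfies them and the first alternative holds for $v_i$, then $v_{i+1}$ satisfies them as well.

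Suppose that the second alternative occurs for some $i$. Then $\eps\le\pm v_i\le1$ in $C_\eps$. After scaling, Lemma~\ref{lem:known}(i) applies to $\beta(v_i)$. It gives $|Dv_i|\le c$ near the origin, that is, $|Dv|\le c/\rho$ a.e.~near $z_o$. If the second alternative never occurs, then $v$ has the essential limit zero at $z_o$. Since $Dv=0$ a.e.~on $\{v=0\}$, the proposition follows.
\end{proof}

\section{A density estimate}

We return to arbitrary $p>1$ and $q>0$ with $q+1<p^*$. The aim of this section is Proposition~\ref{prop:dens}, which takes the place of a comparison estimate. We first show that the limits occurring in its proof are bounded.

\begin{lemma}\label{lem:ancient}
Let $v$ be an entropy solution of \eqref{homk} in $B_6\times\R$ with $|\beta_k(v)||v|^\gamma\in L^1_\loc$. Suppose that for a.e.~$t$ and all $T\ge1$
\begin{equation}\label{anc}
 \int_{B_6}|\beta_k(v(t))|\dx\le K(1+|t|),\qquad\int_{-T}^T\int_{B_6}|Dv|^{p_o}\dz\le KT .
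\end{equation}
Then $Dv\in L^p_\loc(C_4)$, and $|v|\le H$ in $C_2$, where $H=H(n,p,q,\nu,L,K)\ge1$.
\end{lemma}

\begin{proof}
\emph{Step 1: the truncation level.} Let $\ell_o\ge8$ and $\alpha=(p-1)/q_+^2$. For $t<4$ we put
\[
 \ell(t)=\ell_o-t,\qquad\mu(t)=b_k^{-1}(\ell(t)),\qquad M(t)=\ell(t)^\alpha\mu(t).
\]
By \eqref{om2} we have $\ell^{1/q_+}\le\mu\le\ell^{1/q_-}$ and $|M'|\le cM/\ell$. Moreover,
\begin{equation}\label{key}
 b_k(s)\le\ell\,s^{p-1}\qquad\text{for }1\le s\le M .
\end{equation}
This is clear for $s\le\mu$. For $\mu<s\le M$ we have $b_k(s)/\ell\le\ell^{\alpha q_+}\le\mu^{p-1}$. Finally, since $(|v|/\mu)^{q_-}\le1+b_k(|v|)/\ell$, the first assumption in \eqref{anc} gives
\begin{equation}\label{weaknorm}
 \|v(t)\|_{L^{q_-}(B_6)}\le c\,\mu(t).
\end{equation}

\emph{Step 2: a differential inequality.} Let $N$ be large. Constants may depend on $N$, but not on $\ell_o$. With $\vartheta(y)=1-(1-y)_+^2$ we define
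\[
 h(t,s):=s_+^\gamma\,\vartheta\big(s_+/M(t)\big)^N,\qquad W:=\big[h(t,v)\,v_+^{p-1}\big]^{\frac1p}.
\]
For $s>0$ we have $h\approx s^\gamma\min\{1,s/M\}^N$ and $\partial_sh\approx h/s$. Hence $|DW|^p\le c\,\partial_sh(t,v)|Dv|^p$. Also $0\le\partial_th\le ch/\ell$, and $\partial_th=0$ for $s\ge M$. Using \eqref{key} where $v\ge1$, and $h\le cM^{-N}$ where $v<1$, we get
\[
 \cB_{\partial_th}(t,v)\le\frac c\ell\,h(t,v)\,b_k\big(\min\{v_+,M\}\big)\le c\,W^p+c\,M^{-N}.
\]
With $e=pq_-/(N+\gamma+p-1)$, estimate \eqref{weaknorm} implies
\[
 \|W(t)\|_{L^e(B_6)}^p\le c\,M^{-N}\mu^{N+\gamma+p-1}\le c\,\ell^{\frac p{q_-}-\alpha N}.
\]
Let $J$ be the number from Lemma~\ref{lem:interp} for this $e$. Let $\eta=\zeta^J$, where $\zeta$ is a cut-off function between $B_4$ and $B_6$. We use \eqref{entropy} with $h\eta^p$, multiplied by non-negative test functions in $t$. Although $h$ is unbounded, this is justified by truncation, because $|\beta_k(v)||v|^\gamma$ and, by \eqref{exps}, $|v|^\gamma|Dv|^{p-1}$ are locally integrable. After an application of Young's inequality we obtain
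\[
 \frac\d{\d t}\int\cB_h(t,v)\eta^p\dx+\frac1c\int|DW|^p\eta^p\dx\le c\int W^p\zeta^{p(J-1)}\dx+c\,M^{-N}.
\]
Lemma~\ref{lem:interp} now gives
\begin{equation}\label{ode}
 \frac\d{\d t}\int\cB_h(t,v)\eta^p\dx\le c\,\ell^{\frac p{q_-}-\alpha N}.
\end{equation}

\emph{Step 3: the initial term.} By \eqref{anc}, every interval $(-2T,-T)$ with $T\ge1$ contains a set of positive measure on which $\|Dv(t)\|_{L^{p_o}(B_6)}\le c$. For such $t$ the mean value $\bar v$ of $v(t)$ over $B_6$ satisfies $\|v(t)-\bar v\|_{L^m}\le c$, and so $|\bar v|\le c\mu$ by \eqref{weaknorm}. We use $\cB_h\le c\,h\,b_k(v_+)$. Where $v\le2|\bar v|$, this is at most $c\,\mu^\gamma\ell^{1-\alpha N}$. Elsewhere $v\le2|v-\bar v|$, and it is at most $cM^{-\gamma}(1+|v-\bar v|)^{2\gamma+q_+}$. Recall that $2\gamma+q_+\le m$. Thus, for large $N$, $\int\cB_h\eta^p\dx\to0$ along these times as $T\to\infty$.

\emph{Step 4: conclusion.} We integrate \eqref{ode} from $-\infty$. Where $v>2M$ we have $\cB_h\ge\beta_k(2M)-\beta_k(M)\ge c^{-1}$. Hence, for a.e.~$t\in(-4,4)$,
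\[
 \big|\big\{v(t)>2(2\ell_o)^{\alpha+1/q_-}\big\}\cap B_4\big|\le c\,\ell_o^{1+\frac p{q_-}-\alpha N}.
\]
The same holds for $-v$. Since $\ell_o$ and $N$ are arbitrary, $\|v\|_{L^r(C_4)}\le c(r)$ for every $r<\infty$. We may therefore use truncations of $g(s)=s$ in \eqref{entropy} and pass to the limit. This shows $Dv\in L^p_\loc(C_4)$, so $v$ is a weak solution in $C_4$. As $|\{|v|>l\}\cap C_4|\le c\,l^{-\kappa-1}$, Lemma~\ref{lem:DG} applies to $\pm v$ for a sufficiently large $l$.
\end{proof}

We fix $\eta_o\in C_0^\infty(B_8)$ with $\eta_o\ge0$ and $\int\eta_o\dx=1$.

\begin{proposition}\label{prop:dens}
Let $\sigma_o$ be a regularity exponent and $K\ge1$. There is a constant $c_*=c_*(n,p,q,\nu,L,K,\sigma_o,c_o)$, and for every $\Lambda\ge1$ a number $\delta\in(0,\frac14)$, with the following property. Let $k\in\R$, $\nu\le a\le L$, and let $u$ be a weak solution of
\[
 \partial_t\beta_k(u)=\Div\big(a\A(Du)+\A(F)\big)\qquad\text{in }B_8\times(-\tfrac1\delta,\tfrac1\delta).
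\]
Suppose that on every cylinder $C=B_8\times(-T,T)$ with $T\le\frac1\delta$ we have
\begin{equation}\label{d1}
 \fint_C|Du|^{p_o}\dz\le1,\qquad\fint_C|F|^p\dz\le\delta^p,\qquad\fint_C|a-(a)_C|\dz\le\delta,
\end{equation}
and that for a.e.~$t$
\begin{equation}\label{d2}
 \Big|\int\beta_k(u(t))\,\eta_o\dx\Big|\le K(1+|t|).
\end{equation}
Then
\[
 |\{|Du|>\Lambda\}\cap C_1|\le c_*\Lambda^{-\sigma_o}.
\]
If $\sigma_o$ is a regularity exponent for non-negative solutions, the same holds when $u+k\ge0$.
\end{proposition}

\begin{proof}
\emph{Step 1: bounds for $u$.} Let $1\le T\le\frac1{2\delta}$. By \eqref{d1}, $\|Du(t_1)\|_{L^{p_o}(B_8)}\le c$ for all $t_1$ in a subset of $(-2T,-T)$ of positive measure. Let $\mu=(u(t_1))_{B_8}$. Lemma~\ref{lem:slice} gives, for every $\eps>0$,
\[
 \int_{B_8}|\beta_k(u(t_1))-\beta_k(\mu)|\dx\le c\,\frac{\omega(k+\mu,1)}{\omega(k,1)}\le\eps|\beta_k(\mu)|+c(\eps).
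\]
The last inequality follows from \eqref{om3} for bounded $\mu$. For large $|\mu|$ it follows from $|\mu|^{q_-}\omega(k+\mu,1)\le\omega(k+\mu,|\mu|)\approx|\beta(k+\mu)-\beta(k)|$. With a small $\eps$ and \eqref{d2} we obtain $|\beta_k(\mu)|\le cT$, and then $\int_{B_8}|\beta_k(u(t_1))|\dx\le cT$.

Now we use \eqref{renorm} with $g=T_1$, for which $|\beta_k|-c\le\cB_g\le|\beta_k|$. With a spatial cut-off function $\eta$ it gives $\frac\d{\d t}\int\cB_g(u)\eta\le c\int_{B_8}(|\bS|+|F|^p)$. We integrate from $t_1$ and use \eqref{d1} to get
\begin{equation}\label{L1}
 \int_{B_6}|\beta_k(u(t))|\dx\le c\,T\qquad\text{for a.e. }|t|<T .
\end{equation}
In particular $\|u(t)\|_{L^{q_-}(B_6)}\le c(T)$. By the Sobolev--Poincar\'e inequality,
\[
 \|u(t)\|_{L^m(B_6)}\le c(T)+c\|Du(t)\|_{L^{p_o}(B_6)} .
\]
With $\theta=\gamma/(m-q_+)\le\frac1m$, H\"older's inequality yields
\[
 \int_{B_6}|\beta_k(u)||u|^\gamma\dx\le c\bigg[\int_{B_6}|\beta_k(u)|\dx\bigg]^{1-\theta}\bigg[\int_{B_6}(1+|u|)^m\dx\bigg]^\theta\le c(T)\big(1+\|u(t)\|_{L^m}\big).
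\]
So the integrals of $|u|^{p_o}$ and of $|\beta_k(u)||u|^\gamma$ over $B_6\times(-T,T)$ are at most $c(T)$.

\emph{Step 2: passage to the limit.} Consider any sequence $u_j,k_j,a_j,F_j$ that satisfies the hypotheses with $\delta_j\to0$. By Step~1 and \eqref{d1}, Lemma~\ref{lem:comp} applies to a subsequence on each cylinder $B_6\times(-T,T)$. We obtain $k\in[-\infty,\infty]$, $a_o\in[\nu,L]$ and an entropy solution $v$ in $B_6\times\R$, with $u_j\to v$ and $Du_j\to Dv$ a.e. By Fatou's lemma, $v$ satisfies the hypotheses of Lemma~\ref{lem:ancient}. So $v$ is a weak solution with $|v|\le H$ in $C_2$.

If $|k|\le2H$, then $v+k$ is bounded by $3H$. It solves \eqref{hom} after time is rescaled by the factor $a_o\omega(k,1)\approx1$, and it is non-negative if all $u_j+k_j$ are. Since $\sigma_o$ is a regularity exponent, \eqref{scal} and a covering give
\begin{equation}\label{limest}
 \iint_{C_1}|Dv|^{\sigma_o}\dz\le c_1 .
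\end{equation}
If $|k|>2H$, then $\beta_k'\approx1$ and $|\beta_k''|\le c$ on $[-H,H]$. In this case \eqref{limest} follows from Lemma~\ref{lem:known}(i) applied to $w=\beta_k(v)$. The constant $c_1$ depends only on the quantities allowed for $c_*$. For every $\Lambda$ we conclude
\[
 \limsup_{j\to\infty}|\{|Du_j|>\Lambda\}\cap C_1|\le|\{|Dv|\ge\Lambda\}\cap C_1|\le c_1\Lambda^{-\sigma_o}.
\]
Thus, with $c_*=2c_1$, there is no sequence of counterexamples with $\delta_j\to0$.
\end{proof}

\section{Calder\'on--Zygmund estimates: Proof of Theorem~\ref{thm:transfer}}\label{sec:proof}

The scaling $u\mapsto R^{-1}u(x_o+Rx,t_o+R^{q+1}t)$ preserves $\cE$ and, as $R\le1$, does not increase $\mathfrak v$. So we assume $R=1$, and also $\cE>0$. By \eqref{energy},
\begin{equation}\label{top}
 \sup_{|t|<(3/2)^{q+1}}\int_{B_{3/2}}|u(t)|^{q+1}\dx+\iint_{Q_{3/2}}|Du|^p\dz\le c\,\cE .
\end{equation}
Let $1\le R_1<R_2\le\frac32$ and $R_3=\frac12(R_1+R_2)$. The parameters $\Lambda\ge1$ and $\delta\in(0,1)$ will be chosen later. Until then, constants do not depend on them unless this is indicated. We put
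\[
 \mathfrak m:=\big[\mathcal M(|Du|^{p_o}\mathbf 1_{Q_{R_2}})\big]^{\frac1{p_o}}+\tfrac1\delta\big[\mathcal M(|F|^p\mathbf 1_{Q_2})\big]^{\frac1p},\qquad\bE(\lambda):=\{\mathfrak m>\lambda\}.
\]
The set $\bE(\lambda)$ is open. Since $\mathcal M$ is bounded on $L^{p/p_o}$ and on $L^{\sigma/p}$,
\begin{equation}\label{bad}
 |\bE(\lambda)\cap Q_2|\le c(\delta)\,\cE\lambda^{-p}.
\end{equation}
We also define
\[
 \lambda_o:=\cE^{\frac1{q+1}}+\cE^{\frac dp},\quad
 \rho_\lambda:=\bigg[\frac{\cE^{\frac1{q+1}}}\lambda\bigg]^{\frac{q+1}{n+q+1}},\quad
 \tau_\lambda:=\lambda^{q+1-p}\rho_\lambda^{q+1}=\bigg[\frac{\cE^{\frac dp}}\lambda\bigg]^{p-\frac{n(q+1)}{n+q+1}}.
\]
Then $\rho_\lambda^n\tau_\lambda=\cE\lambda^{-p}$. The last exponent is positive because $q+1<p^*$. So for any $\eps_1>0$ there is a number
\begin{equation}\label{lam1}
 \lambda_1=c(\eps_1)(R_2-R_1)^{-\kappa}\lambda_o,\qquad\kappa=\kappa(n,p,q),
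\end{equation}
such that $\rho_\lambda+\tau_\lambda\le\eps_1(R_2-R_1)$ for $\lambda\ge\lambda_1$. All cylinders in Sections~\ref{ss:cov} and~\ref{ss:level} meet $Q_{R_1}$ and have radius at most $c(\delta)\rho_\lambda$ and height at most $c(\delta)\tau_\lambda$. We choose $\eps_1<\frac12$, depending on $\delta$ and $\mathfrak v$, so small that such cylinders lie in $Q_{R_3}$, that their radii are at most $\frac14(R_2-R_1)$, and that the mean oscillation of $a$ on them is at most $\delta$. We fix $\lambda\ge\lambda_1$.

\subsection{The intrinsic geometry}
We call a time \emph{regular} if it is a Lebesgue point of $t\mapsto\beta(u(t))$ and of $t\mapsto|Du(t)|^{p_o}$, as maps into $L^1(B_{3/2})$, and if $u(t)$ belongs to $W^{1,p}(B_{3/2})$ and obeys \eqref{top}. Let $\bG$ be the set of $z=(x,t)\in Q_{R_3}\setminus\bE(\lambda)$ such that $t$ is regular and $x$ is a Lebesgue point of $u(t)$. It has full measure in $Q_{R_3}\setminus\bE(\lambda)$.

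Let $z\in\bG$, and let $B\subset B_{R_2}$ be a ball of radius $\rho$ that contains $x$. Shrinking the height of a cylinder over $B$, we find $\fint_B|Du(t)|^{p_o}\dx\le\lambda^{p_o}$. Poincar\'e's inequality along a chain of such balls gives
\[
 |u(z)-(u(t))_B|\le c\,\lambda\rho .
\]
With $B=B_{\rho_\lambda}(x)$ and \eqref{top} we deduce
\begin{equation}\label{usize}
 |u(z)|\le c\,\lambda\rho_\lambda+c\,(\cE\rho_\lambda^{-n})^{\frac1{q+1}}\le c\,\lambda\rho_\lambda .
\end{equation}
Let $\eta_B$ be the function $\eta_o$, transplanted to $B$ and normalized to have integral one. We test \eqref{eq} with $\eta_B$ between $t$ and a regular time $s$ with $|s|<R_2^{q+1}$. Since $z\notin\bE(\lambda)$, the mean value of $|Du|^{p-1}+|F|^{p-1}$ over the corresponding cylinder is at most $2\lambda^{p-1}$. Together with Lemma~\ref{lem:slice} this gives the gluing estimate
\begin{equation}\label{glue}
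 \Big|\int\beta(u(s))\,\eta_B\dx-\beta(u(z))\Big|\le c\,\omega(u(z),\lambda\rho)+c\,\lambda^{p-1}\frac{|s-t|}\rho .
\end{equation}
For $z\in\bG$ and $r>0$ we define the intrinsic time length
\[
 \tau(z,r):=\lambda^{1-p}\,r\,\omega(u(z),\lambda r).
\]
By \eqref{om2}, \eqref{om3} and \eqref{usize},
\begin{equation}\label{tau}
\begin{gathered}
 \theta\,\tau(z,r)\le\tau(z,\theta r)\le\theta^{1+q_+}\tau(z,r)\quad\text{for }\theta\ge1,\\
 \tau(z,r)\approx\lambda^{q+1-p}r^{q+1}\quad\text{for }r\ge\rho_\lambda .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:geo}
Let $z,z'\in\bG$ and $r\le\frac14(R_2-R_1)$. If $|x-x'|\le r$ and $|t-t'|\le\tau(z,r)+\tau(z',r)$, then $|u(z)-u(z')|\le c\lambda r$ and $\tau(z,r)\approx\tau(z',r)$.
\end{lemma}

\begin{proof}
We apply \eqref{glue} to $z$ and to $z'$, both times with $B=B_{2r}(x)$ and $s=t'$. Let $D=|u(z)-u(z')|$. By \eqref{om1},
\[
 \omega(u(z),D)+\omega(u(z'),D)\le c\,|\beta(u(z))-\beta(u(z'))|\le c\big[\omega(u(z),\lambda r)+\omega(u(z'),\lambda r)\big].
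\]
Now \eqref{om2} gives $D\le c\lambda r$, and \eqref{om3} gives the second claim.
\end{proof}

\subsection{Covering property}\label{ss:cov}
For $z\in\R^{n+1}$ and $z'\in\bG$ we put
\[
 P_r(z;z'):=B_r(x)\times\big(t-\tau(z',r),\,t+\tau(z',r)\big).
\]
For $z\in\bE(\lambda)\cap Q_{R_1}$ we define the intrinsic distance to $\bG$ by
\[
 r(z):=\inf\big\{r>0:\ z'\in P_r(z;z')\text{ for some }z'\in\bG\big\}.
\]
It is positive, because $\bE(\lambda)$ is open and, by \eqref{tau}, $\tau(z',r)\to0$ uniformly as $r\to0$. Moreover, $r(z)\le c(\delta)\rho_\lambda$. Indeed, by \eqref{tau} all cylinders $P_{\theta\rho_\lambda}(z;z')$ with a given $\theta\ge1$ contain one fixed cylinder of measure $c^{-1}\theta^{n+q+1}\cE\lambda^{-p}$. If $\theta=\theta(\delta)$ is large, this cylinder contains a point of $\bG$, by \eqref{bad}.

For each such $z$ we choose $r_z<2r(z)$ and $z'\in\bG$ with $z'\in P_z:=P_{r_z}(z;z')$.

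\begin{lemma}\label{lem:cover}
There are $\vartheta\in(0,\frac12]$ and $\hat c\ge1$, depending only on $n,p,q,\nu,L$, with the following properties.
\begin{enumerate}
\item[(i)] The cylinder $P_{\vartheta r_z}(z;z')$ does not meet $\bG$.
\item[(ii)] There are countably many points $z_i$ such that the cylinders $P_{z_i}$ are disjoint and the cylinders $\widehat P_i:=P_{\hat c\,r_{z_i}}(z_i';z_i')$ cover $\bE(\lambda)\cap Q_{R_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $z''\in\bG\cap P_{\vartheta r_z}(z;z')$. Lemma~\ref{lem:geo} applies to $z'$ and $z''$ with radius $2r_z$. Together with \eqref{tau} it gives $\tau(z',\vartheta r_z)\le c\vartheta\,\tau(z'',r_z/2)$. If $c\vartheta\le1$, then $z''\in P_{r_z/2}(z;z'')$. This contradicts $r_z<2r(z)$.

(ii) We sort the cylinders $P_z$ by the dyadic size of their radii. Starting with the largest class, we successively select maximal families that are disjoint from each other and from all earlier choices. Then every $P_z$ meets a selected $P_{z_i}$ with $r_z\le2r_i$, where $r_i:=r_{z_i}$. We have $|x'-x_i'|\le6r_i$ and
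\[
 |t'-t_i'|\le2\tau(z',r_z)+2\tau(z_i',r_i)\le\tau(z',6r_i)+\tau(z_i',6r_i).
\]
By Lemma~\ref{lem:geo} and \eqref{tau}, $\tau(z',r_z)\le c\,\tau(z_i',r_i)$. Hence $P_z\subset\widehat P_i$ if $\hat c$ is large.
\end{proof}

\subsection{Estimates on level sets}\label{ss:level}
Fix $i$ and write $z'=z_i'$, $r=\hat c\,r_i$ and $\tau=\tau(z',r)$. Let
\[
 \tilde u(x,t):=\frac{u(x'+rx,\,t'+\tau t)-u(z')}{\lambda r},\qquad k:=\frac{u(z')}{\lambda r}.
\]
Let $\tilde a$ and $\tilde F$ be the functions $a$ and $F/\lambda$ in the new variables. Since $\beta(u)-\beta(u(z'))=\omega(u(z'),\lambda r)\beta_k(\tilde u)$, the definition of $\tau$ gives
\[
 \partial_t\beta_k(\tilde u)=\Div\big(\tilde a\A(D\tilde u)+\A(\tilde F)\big)\qquad\text{in }B_8\times(-\tfrac1\delta,\tfrac1\delta).
\]
Condition \eqref{d1} holds because $z'\notin\bE(\lambda)$ and by the choice of $\eps_1$. Condition \eqref{d2} is \eqref{glue} for the ball $B_{8r}(x')$, and it holds with $K=K(n,p,q,L)$. If $u\ge0$, then $\tilde u+k\ge0$.

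We now let $\delta$ be the number that Proposition~\ref{prop:dens} assigns to $\Lambda$. The proposition, \eqref{tau} and Lemma~\ref{lem:cover}(i) give
\[
 |\{|Du|>\Lambda\lambda\}\cap\widehat P_i|\le c\Lambda^{-\sigma_o}|\widehat P_i|\le c\Lambda^{-\sigma_o}|P_{\vartheta r_i}(z_i;z_i')|\le c\Lambda^{-\sigma_o}|P_{z_i}\cap\bE(\lambda)| .
\]
Since $|Du|\le\lambda$ a.e.~in $Q_{R_1}\setminus\bE(\lambda)$, summation over $i$ yields
\begin{equation}\label{goodlam}
 |\{|Du|>\Lambda\lambda\}\cap Q_{R_1}|\le c\,\Lambda^{-\sigma_o}|\bE(\lambda)|\qquad\text{for all }\lambda\ge\lambda_1,
\end{equation}
with $c$ independent of $\Lambda$ and $\delta$.

\subsection{Proof of the gradient estimate}
As we do not yet know that $Du\in L^\sigma$, we work with a truncated power. For $j\ge1$ let
\[
 \Phi(s):=\int_0^s\lambda^{p-1}\min\{\lambda,j\}^{\sigma-p}\,\d\lambda\approx s^p\min\{s,j\}^{\sigma-p}.
\]
Then $\Phi(\theta s)\le\theta^\sigma\Phi(s)$ for $\theta\ge1$. Let $f=|Du|\mathbf 1_{Q_{R_2}}$ and $p_1=\frac12(p_o+p)$. Splitting $f$ at the height $\lambda$ and using the boundedness of $\mathcal M$ on $L^{p_1/p_o}$, we get
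\[
 \big|\big\{[\mathcal M(f^{p_o})]^{1/p_o}>2\lambda\big\}\big|\le c\,\lambda^{-p_1}\iint_{\{f>\lambda\}}f^{p_1}\dz .
\]
We multiply by $\Phi'(\lambda)$, integrate, and use $\int_0^s\lambda^{-p_1}\Phi'(\lambda)\,\d\lambda\le c\,s^{-p_1}\Phi(s)$. For the second term in $\mathfrak m$ we use $\Phi(s)\le s^\sigma$. This gives
\[
 \iint_{\R^{n+1}}\Phi(\mathfrak m)\dz\le c\iint_{Q_{R_2}}\Phi(|Du|)\dz+c(\delta)\,\cE^{\frac\sigma p}
\]
with constants independent of $j$. From \eqref{goodlam} and \eqref{top} we now obtain
\begin{align*}
 \iint_{Q_{R_1}}\Phi(|Du|)\dz&\le\Lambda^\sigma\int_0^\infty\Phi'(\lambda)\,|\{|Du|>\Lambda\lambda\}\cap Q_{R_1}|\,\d\lambda\\
 &\le c\,\Lambda^\sigma\lambda_1^{\sigma-p}\cE+c\,\Lambda^{\sigma-\sigma_o}\iint_{Q_{R_2}}\Phi(|Du|)\dz+c(\delta)\,\cE^{\frac\sigma p}.
\end{align*}
Since $\sigma<\sigma_o$, we can choose $\Lambda$ with $c\Lambda^{\sigma-\sigma_o}\le\frac12$. This fixes $\delta$ and then $\eps_1$. The number $\frac1p$ lies between $\frac1{q+1}$ and $\frac dp$, so $\cE^{1/p}\le\lambda_o$. In view of \eqref{lam1} we arrive at
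\[
 \iint_{Q_{R_1}}\Phi(|Du|)\dz\le\frac12\iint_{Q_{R_2}}\Phi(|Du|)\dz+\frac{c\,\lambda_o^{\sigma-p}\,\cE}{(R_2-R_1)^{\kappa(\sigma-p)}} .
\]
The integrals are finite because $\Phi(s)\le j^{\sigma-p}s^p$. Lemma~\ref{lem:iter} gives $\iint_{Q_1}\Phi(|Du|)\dz\le c\lambda_o^{\sigma-p}\cE$, and \eqref{main} follows as $j\to\infty$. This proves Theorem~\ref{thm:transfer}, and with it Theorems~\ref{thm:T} and~\ref{thm:F}.\qed

\section{Counterexamples: Proof of Theorem~\ref{thm:sharp}}

\subsection{The case $q+1\ge p^*$}
We use two well-known separable solutions. Let $q+1>p^*$ and $b=\frac p{q+1-p}$, so that $(b+1)p=b(q+1)<n$. We have $\Delta_p|x|^{-b}=-b^{p-1}(n-bq)|x|^{-bq}$ in the sense of distributions. So a positive multiple of $(1-t)_+^{b/p}|x|^{-b}$ is a weak solution of \eqref{hom}. Its gradient is not in $L^\sigma_\loc$ for $\sigma\ge\frac n{b+1}$.

Let $q+1=p^*$. A positive multiple $W$ of $(1+|x|^{p'})^{-(n-p)/p}$ satisfies $-\Delta_pW=\frac q{q+1-p}W^q$. Then
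\[
 u_\mu(x,t)=(1-t)_+^{\frac1{q+1-p}}\,\mu^{\frac{n-p}p}\,W(\mu x)
\]
solves \eqref{hom}. As $\mu\to\infty$, the quantity $\cE$ stays bounded, while $\|Du_\mu\|_{L^\sigma(Q_1)}\to\infty$ for every $\sigma>p$.

\subsection{Sign-changing solutions}
Let $n=p=2$ and let $q\ge4$ be large. We construct a self-similar solution whose negative phase shrinks to a point. Its exponent is found by shooting, as for the focusing solutions in \cite{AG}. For $\alpha\in(0,1]$ let $U$ be the maximal solution of
\[
 U''+\frac{U'}r=|U|^{q-1}(rU'-\alpha U),\qquad U(0)=-1,\quad U'(0)=0 .
\]
Put $P=rU'$, $W=P-\alpha U$ and $K=r^2|U|^{q-1}$. With a dot denoting $r\frac\d{\d r}$,
\[
 \dot U=P,\qquad\dot P=KW,\qquad\dot W=KW-\alpha P .
\]
As long as $W>0$, both $P$ and $U$ increase. Hence $U$ has a first zero $r_o$, and $W>0$ on $[0,r_o]$. Let $P_o=P(r_o)$. For $r\le1$ we have $P\le r^2$ and $U\le-1+\frac12r^2$. Let $\mathcal A$ be the set of $\alpha\in(0,1]$ for which $W$ has a zero. Since $\dot W<0$ at the first zero, $\mathcal A$ is relatively open.

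\emph{Step 1: $1\in\mathcal A$.} Let $\alpha=1$. On $[0,r_o]$, integration of $\dot P\ge r^2|U|^q$ gives $K|U|\le2P$. At $r=q^{-1/2}$ this yields $P\ge\frac1{4q}$, and so $r_o\le\mathrm e^{4q}$. Suppose that $P(r_1)=\frac3{q-1}$ for some $r_1<r_o$. On $(r_1,r_o)$ we then have
\[
 \dot K=K\Big[2-\frac{(q-1)P}{|U|}\Big]\le-\frac{(q-1)KP}{3|U|},\qquad W\le P+1\le\tfrac23(q-1)P .
\]
Thus $\dot P\le-2|U(r_1)|\dot K$, and $P_o\le P(r_1)+2K(r_1)|U(r_1)|\le5P(r_1)$. In any case, therefore, $P_o\le\frac{15}{q-1}$.

Assume that $W$ stays positive. On $[r_o,\mathrm e^2r_o]$, as long as $P\le2P_o$, we have $0\le U\le4P_o$ and
\[
 K\le\mathrm e^{8q+4}\Big(\frac{60}{q-1}\Big)^{q-1}\le\frac14
\]
for large $q$. Then $\dot P\le P/4$, so that $P\le\sqrt{\mathrm e}\,P_o<2P_o$ on the whole interval. At its right endpoint $U\ge2P_o>P$, which contradicts $W>0$.

\emph{Step 2: a bound for $\alpha\in\mathcal A$.} Between $r_o$ and the first zero of $W$, the function $y=W/U$ is positive. It satisfies $\dot y=Ky-(y+\alpha)^2$, and $\dot K=K(2+(q-1)(y+\alpha))$. Hence
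\[
 (Ky)^{\displaystyle\cdot}\ge K(Ky-\alpha^2).
\]
If $Ky>\alpha^2$ at some point, this inequality would persist and $W$ would never vanish. Therefore, on this interval,
\begin{equation}\label{shoot}
 \ddot U=KW\le\alpha^2U .
\end{equation}

\emph{Step 3: the critical exponent.} For all $\alpha$ we have $P_o\ge\int_{-1/2}^0|s|^{q-1}\d s=:2\eps$. If $\alpha\in\mathcal A$ and $\alpha\le\eps$, then $U$ reaches the value one before $W$ vanishes, and there $KW\ge\eps>\alpha^2$. This contradicts \eqref{shoot}. So $\alpha:=\inf\mathcal A$ lies in $(0,1)$ and does not belong to $\mathcal A$. For this $\alpha$ we have $W>0$ throughout. By continuous dependence, \eqref{shoot} holds for all $r>r_o$. Consequently $U$ exists globally, and $r^{-\alpha}U$ increases to a finite limit.

With $b=1/(2+\alpha(q-1))$, the function
\[
 u(x,t)=|t|^{\alpha b}\,U\big(\sqrt{bq}\,|x|/|t|^b\big)
\]
solves \eqref{hom} for $t<0$. It is bounded on bounded sets and converges to a multiple of $|x|^\alpha$ as $t\uparrow0$. By \eqref{energy}, $Du\in L^2(B_1\times(-1,0))$. We continue $u$ to $B_1\times(0,1)$ as a weak solution with this initial datum and zero lateral values, which exists by \cite{AL}. The result is a weak solution in $C_1$. For small $\rho$ and large $\sigma$,
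\[
 \iint_{C_\rho}|Du|^\sigma\dz\ge c^{-1}\int_{-\rho}^0|t|^{b(2-(1-\alpha)\sigma)}\,\d t=\infty .
\]
This completes the proof of Theorem~\ref{thm:sharp}.\qed

\end{document}
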